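\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{Org}{Organisation of the paper}
\newtheorem*{Nota}{Notations}
\newtheorem*{Ineq}{Classical inequalities}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\br}[1]{\langle #1\rangle}

\title{A strict bound on the anomalous dimension of percolation\\ below six dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

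\begin{document}
\maketitle

\begin{abstract}
We consider nearest-neighbour Bernoulli percolation on $\Z^d$ with $d\in\{3,4,5\}$, and show that the critical two-point function is not $O(|x|^{-2d/3})$. This excludes the decay rate at which the triangle diagram diverges only logarithmically, a rate which does occur for long-range percolation in the same dimensions. As a consequence, if the exponent $\eta$ exists in the bounded-ratio sense, then $\eta<(6-d)/3$, and the mean-field bounds on the susceptibility and the cluster volume can be improved by a power: $\gamma>1$ and $\delta>2$. The proof reverses the Simon--Lieb inequality at randomised stopping times along an open path, with a subpolynomial loss.
\end{abstract}

\section{Introduction}

The critical exponents of Bernoulli percolation are expected to differ from their mean-field values in every dimension $d<6$. Chayes and Chayes \cite{CC} and Tasaki \cite{Tas} showed that they cannot \emph{all} be mean-field there. Their inequalities do not say which exponents change. In particular, they allow the exponents $\gamma$ and $\delta$, which describe the sizes of clusters, to keep their mean-field values $1$ and $2$, provided that clusters are stretched enough in space. In this paper we rule out that scenario whenever the critical two-point function decays as a pure power.

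Let $\PP_p$ be the law of bond percolation with parameter $p$ on the nearest-neighbour lattice $\Z^d$. Let $p_c$ be the critical point and $\cC(x)$ the cluster of $x$. We write $\PP=\PP_{p_c}$, and
\[
\tau(x,y):=\PP[x\lr y],\qquad \tau(x):=\tau(0,x),\qquad \chi(p):=\E_p[|\cC(0)|].
\]
It is conjectured that, for $d\neq6$, there is an exponent $\eta$, the \emph{anomalous dimension}, such that
\begin{equation}\tag{$*$}\label{eq:star}
\tau(x)\asymp (1\vee|x|)^{-(d-2+\eta)}.
\end{equation}
One also expects that $\chi(p)=(p_c-p)^{-\gamma+o(1)}$ and $\PP[|\cC(0)|\ge n]=n^{-1/\delta+o(1)}$. The bounds $\gamma\ge1$ and $\delta\ge2$ hold in all dimensions \cite{AN,AB}. They are equalities if the \emph{triangle diagram} $\sum_{x,y}\tau(0,x)\tau(x,y)\tau(y,0)$ is finite \cite{AN,BA}, which is known for $d\ge11$ \cite{HS,FH}. Under \eqref{eq:star}, this diagram is finite if $\eta>(6-d)/3$ and diverges logarithmically if $\eta=(6-d)/3$.

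\begin{Nota}
We write $|x|$ for the $\ell^\infty$ norm, $\br x:=1\vee|x|$, $\Lambda_s(x):=\{y\in\Z^d:|y-x|\le s\}$, $\Lambda_s:=\Lambda_s(0)$, and $\chi_s:=\sum_{x\in\Lambda_s}\tau(x)$. The symbols $\lesssim,\gtrsim,\asymp$ denote comparisons up to positive constants. All lattice paths are self-avoiding, and $\pi[x,y]$ is the part of a path $\pi$ between two of its vertices. An oriented edge $e$ has tail $e^-$ and head $e^+$. The configuration $\omega^e$ is $\omega$ with $e$ closed.
\end{Nota}

\begin{Ineq}
For increasing events $E,F$, the Harris--FKG and BK inequalities give $\PP[E\circ F]\le\PP[E]\PP[F]\le\PP[E\cap F]$, where $\circ$ denotes disjoint occurrence. We also use the tree-graph inequalities \cite{AN}, the first of which is $\PP[x\lr y\lr z]\le\sum_u\tau(x,u)\tau(y,u)\tau(z,u)$. See \cite{Gri} for these facts, and for $\lim_{s\to\infty}\chi_s=\infty$.
\end{Ineq}

\subsection{A lower bound on the two-point function}

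Our first result needs no assumption.

\begin{Thm}\label{thm:main}
Let $d\in\{3,4,5\}$. Then
\[
\limsup_{|x|\to\infty}\,|x|^{2d/3}\,\tau(x)=\infty.
\]
\end{Thm}

The classical bound of this type is due to Hammersley \cite{Ham}. It states that $\sum_{|x|=s}\tau(x)\gtrsim1$, and so has the exponent $d-1$ in place of $2d/3$. A bound valid at every point, with exponent $d^2/(d-1)$, is proved in \cite{BD}. Dewan and Muirhead \cite{DM} showed that the one-arm exponent is at most $d/3$. The square of the one-arm probability bounds $\tau$ from above, so this does not give a lower bound on $\tau$. In the other direction, polynomial upper bounds on $\tau$ have only just become available, see \cite{Feng}.

The analogue of Theorem \ref{thm:main} is false for long-range percolation. If $x$ and $y$ are joined by an edge with probability of order $|x-y|^{-4d/3}$ and $d<6$, Hutchcroft \cite{Hut3} proved that the critical two-point function is of order $|x|^{-2d/3}$ and that $\delta=2$. A proof therefore has to use the continuity of open paths.

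\subsection{Critical exponents}

\begin{Thm}\label{thm:exp}
Let $d\in\{3,4,5\}$ and suppose that \eqref{eq:star} holds for some $\eta$. Then
\[
\eta<\frac{6-d}3 .
\]
Define $\delta_0>2$ and $\gamma_0>1$ by $\frac1{\delta_0}=\frac{d-2+\eta}{d+2-\eta}$ and $\gamma_0=2-\frac2{\delta_0}$. For all $n\ge1$ and $p\in[p_c/2,p_c)$,
\[
\E[|\cC(0)|\wedge n]\gtrsim n^{1-1/\delta_0},\qquad \chi(p)\gtrsim(p_c-p)^{-\gamma_0}.
\]
In particular, $\delta>2$ and $\gamma>1$ whenever these exponents exist.
\end{Thm}

Thus Hammersley's bound $\eta\le1$ improves to $\eta<1$, $\eta<2/3$ and $\eta<1/3$ in dimensions $3$, $4$ and $5$. For the three-dimensional Ising model, the corresponding non-strict bound $\eta\le1/2$ is due to Duminil-Copin and Panis \cite{DP2}.

The new content of Theorem \ref{thm:exp} is the bound on $\eta$. The passage to $\delta$ and $\gamma$ is a form of the inequalities of Hutchcroft \cite{Hut1} and Newman \cite{New}. We stress that \eqref{eq:star} is not known in these dimensions, and that we do not prove $\gamma>1$ or $\delta>2$ without it.

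\subsection{Strategy of proofs}

Let $\alpha:=d/3$, so that $1\le\alpha\le5/3$. We suppose that
\begin{equation}\tag{H}\label{eq:H}
\tau(x)\lesssim g(x):=\br x^{-2\alpha},
\end{equation}
and look for a contradiction. Under \eqref{eq:H}, open paths in $\Lambda_r$ typically have at most $r^{\alpha+o(1)}$ vertices. We will show that they nevertheless oscillate like a simple random walk, which needs $r^2$ steps to cross this box.

Above six dimensions, diffusive bounds were obtained by reversing the Simon--Lieb inequality in \cite{DP1,PS}. Panis and Schapira \cite{PS} do this by joining two connections through a pivotal edge, at a vertex where the cluster is regular in the sense of \cite{KN}. We also glue through a pivotal edge, but we face two further difficulties.

The first is that \eqref{eq:H} is marginal. It allows an open path and an independent large cluster attached to its tip to have of order $\log r$ contacts, and removing these would cost a power of $r$. We construct a law on large clusters which are \emph{thin}: they have $o(s^{2\alpha})$ vertices in $\Lambda_s$ on average. This plays the role of the hydrodynamic condition of \cite{Hut3}. A thin cluster has $o(\log r)$ contacts, even with an atypical open path, so gluing costs only $r^{o(1)}$.

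The second is that the law of the glued cluster is imposed on us, and we know little about its backbone beyond symmetry. We can, however, choose where to glue. We do so at a stopping time obtained by letting the path make a random number of steps at each of many scales. At most scales, the steps around this time are then nearly stationary, and the next step is nearly symmetric given the earlier ones. The only stationary sign sequence with this property is that of simple random walk.

\begin{Org}
Section \ref{sec:prelim} collects basic estimates. Thin clusters are constructed in Section \ref{sec:thin}, and the gluing inequality is proved in Section \ref{sec:glue}. Theorem \ref{thm:main} is deduced in Section \ref{sec:osc} and Theorem \ref{thm:exp} in Section \ref{sec:exp}. \textbf{In Sections \ref{sec:prelim}--\ref{sec:osc} we assume \eqref{eq:H}}, write $p=p_c$, and let constants depend on the constant in \eqref{eq:H}.
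\end{Org}

\section{Canonical paths and dominated measures}\label{sec:prelim}

Since $\tau(x)\to0$, uniqueness of the infinite cluster \cite{AKN} and the FKG inequality imply that all clusters are finite. As $d=3\alpha$, for $\alpha<b<3\alpha$ and $s\ge1$ we have
\begin{equation}\label{eq:conv}
\sum_{v\in\Lambda_s(y)}g(x-v)\lesssim s^\alpha,\qquad \sum_vg(x-v)\br v^{-b}\lesssim\br x^{\alpha-b},\qquad\sum_{|v|\ge s}g(v)^2\lesssim s^{-\alpha}.
\end{equation}

Let $\cT_e(x,y)$ be the event that, in $\omega^e$, we have $x\lr e^-$ and $e^+\lr y$ but not $x\lr y$. If $\cT_e(x,y)$ occurs and $e$ is open, we call $e$ a \emph{bridge from $x$ to $y$}. All open paths from $x$ to $y$ cross the bridges in the same order.

Give each vertex an independent uniform ordering of its incident edges. This orders the paths from $x$ to $y$ lexicographically, and we call the first open one \emph{canonical}. Let $\Gamma_y$ be the canonical path from $0$ to $y$. It is the path found by depth-first search; similar choices are made in \cite{Gla,Feng}. From now on, a cluster is a subgraph together with the orderings at its vertices, so it determines its canonical paths. A canonical path which crosses a bridge consists of that bridge and of the canonical paths on its two sides.

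\begin{Lem}\label{lem:prefix}
If $\pi$ is a path from $0$ to $u$, then $\PP[\Gamma_z\textup{ begins with }\pi]\le\PP[\Gamma_u=\pi]\,\tau(u,z)$.
\end{Lem}

\begin{proof}
If $\Gamma_z$ begins with $\pi$, then $\Gamma_u=\pi$. Otherwise we could follow an earlier path to $u$ until it meets $\Gamma_z[u,z]$, continue along the latter, and get a path earlier than $\Gamma_z$. Moreover, $u$ is connected to $z$ without using edges of $\pi$. Condition on the orderings and on $\pi$ being open. Then $\{\Gamma_u=\pi\}$ is decreasing and the second event is increasing, so the FKG inequality applies.
\end{proof}

\begin{Def}
An \emph{arm} is a pair $(C,z)$, where $C$ is a possible finite value of $\cC(0)$ and $z\in C$. For $B<\infty$ and an integer $\rho\ge1$, a probability measure $Q$ on arms is \emph{$(B,\rho)$-dominated} if
\[
Q(C,z)\le B\,\chi_{2\rho}^{-1}\,\PP[\cC(0)=C]\,\one\{z\in\Lambda_\rho\}.
\]
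For an arm, let $M_s:=|C\cap\Lambda_s|$, and let $P_s$ be the number of bridges from $0$ to $z$ with tail in $\Lambda_s$.
\end{Def}

In estimates on dominated measures, constants may depend on $B$ but not on $\rho$. The function $\tau$ is positive definite \cite{AN}, and so is $\phi(z):=\prod_i(1-|z_i|/2\rho)_+$. Hence $\tau*\phi$ is maximal at $0$, which gives
\begin{equation}\label{eq:leg}
\sup_u\sum_{z\in\Lambda_\rho}\tau(u,z)\le2^d\chi_{2\rho}.
\end{equation}
So, when the BK inequality is applied under a dominated measure, the last connection to $z$ contributes only a constant.

\begin{Lem}\label{lem:mom}
If $Q$ is dominated, then $Q[a\in C]\lesssim\br a^{-\alpha}$ and $Q[M_s^2]\lesssim s^{4\alpha}$.
\end{Lem}

\begin{proof}
The tree-graph inequality and \eqref{eq:leg} give $Q[a\in C]\lesssim g*g(a)\lesssim\br a^{-\alpha}$. Let $\psi:=g*\one_{\Lambda_s}$. Then $g*\psi\lesssim s^{2\alpha}$ and $\psi(u)\lesssim s^\alpha(1\wedge s/\br u)^{2\alpha}$. The three trees in the four-point inequality give
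\[
Q[M_s^2]\lesssim\sum_ug(u)\psi(u)\,(g*\psi)(u)+\sum_u(g*g)(u)\,\psi(u)^2\lesssim s^{4\alpha}.\qedhere
\]
\end{proof}

\section{Thin arms}\label{sec:thin}

This section shows that the first bound of Lemma \ref{lem:mom} can be improved on average, for a well-chosen $Q$.

\begin{Prop}\label{prop:thin}
There exist $B<\infty$ and $f:\Z^d\to[0,\infty)$, with
\begin{equation}\label{eq:f}
f(a)\lesssim\br a^{-\alpha}\qquad\text{and}\qquad\sum_{a\in\Lambda_s}f(a)=o(s^{2\alpha})\quad\text{as }s\to\infty,
\end{equation}
such that the following holds. For every $r$, there are $\rho\ge r$ and a $(B,\rho)$-dominated measure $Q$, invariant under the lattice symmetries fixing $0$, such that $Q[|z|>2r]=1$ and $Q[a\in C]\le f(a)$ for all $a\in\Lambda_{3r}$.
\end{Prop}

\subsection{Volume and bridges}

We first show that $M_s$ is of order $s^{2\alpha}$ roughly when $P_s$ is of order $s^\alpha$. One direction uses the decomposition at a last pivotal edge from \cite{AB}. The other uses the fluctuation bound of \cite{AKN,New}.

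\begin{Lem}\label{lem:MtoP}
Let $Q$ be dominated, $K\ge4$, $s\ge1$ and $\zeta>0$. Then
\begin{align}
Q[M_s]&\lesssim s^\alpha+K^{-\alpha}s^{2\alpha}+\sum_{a\in\Lambda_s}\ \sum_{e:\,e^-\in\Lambda_{Ks}}\PP[\cT_e(0,a)],\label{eq:M1}\\
Q[M_s\one\{P_{Ks}\le\zeta s^\alpha\}]&\lesssim s^\alpha+(K^{-\alpha}+\zeta)s^{2\alpha}.\label{eq:M2}
\end{align}
\end{Lem}

\begin{proof}
Let $a,z\in\cC(0)$. If no edge is a bridge from $0$ to both $a$ and $z$, then $\{0\lr a\}\circ\{0\lr z\}$ occurs, by Menger's theorem. Otherwise, let $e$ be the last such edge and $A$ the cluster of $0$ in $\omega^e$. Then $\{e^+\lr a\}\circ\{e^+\lr z\}$ occurs off $A$.

Let $N_e$ count the bridges from $0$ to $e^-$ with tail in $\Lambda_{Ks}$. It is a function of $A$, and $N_e\le P_{Ks}$. Conditioning on $A$ and using the BK inequality and \eqref{eq:leg}, we get for $m\le\infty$
\[
Q[a\in C,\ P_{Ks}\le m]\lesssim\tau(a)+\sum_e\PP[e\text{ is a bridge from $0$ to $a$},\ N_e\le m].
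\]
If $a\in\Lambda_s$, the edges with $e^-\notin\Lambda_{Ks}$ contribute $O((Ks)^{-\alpha})$ by \eqref{eq:conv}. Summing over $a$ with $m=\infty$ gives \eqref{eq:M1}. In any configuration, at most $m+1$ of the remaining edges are counted, so they contribute at most $(m+1)\tau(a)$. This gives \eqref{eq:M2}.
\end{proof}

\begin{Lem}\label{lem:PtoM}
Let $Q$ be dominated, $s\ge1$, $\zeta>0$ and $\kappa s^\alpha\ge2$. Then
\[
Q[P_s\ge\kappa s^\alpha,\ M_s\le\zeta s^{2\alpha}]\lesssim\kappa^{-2}\sqrt\zeta.
\]
\end{Lem}

\begin{proof}
Put $m:=\zeta s^{2\alpha}$ and $M:=|\cC(0)\cap\Lambda_s|$. On the event considered, there are at least $\kappa^2s^{2\alpha}/4$ pairs of bridges $e,e'$ with tails in $\Lambda_s$ and $e$ before $e'$. Close $e'$, at the cost of a constant factor, and condition on the cluster of $0$. The connection from the head of $e'$ to $z$ is handled by \eqref{eq:leg}. Writing $a$ for the tail of $e'$, we find that the probability is $O(\kappa^{-2}s^{-2\alpha}\Sigma)$, where
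\[
\Sigma:=\E\Big[\one\{M\le m\}\sum_{a\in\Lambda_s}\#\{\text{bridges from $0$ to $a$ with tail in }\Lambda_s\}\Big].
\]
Let $\Psi:=M\wedge m$, and let $E_s$ be the set of unoriented edges meeting $\Lambda_s$. If $M\le m$, then $\Psi(\omega)-\Psi(\omega^e)$ counts the $a\in\Lambda_s$ for which $e$ is a bridge from $0$ to $a$. Since $\Psi$ is increasing,
\[
\Sigma\le\sum_{e\in E_s}\E[\Psi(\omega)-\Psi(\omega^e)]=\frac1{1-p}\sum_{e\in E_s}\E[\Psi\,(\omega_e-p)]=\frac{\E[\Psi h]}{1-p},
\]
where $h$ is the sum of $\omega_e-p$ over the $e\in E_s$ which meet $\cC(0)$. The last equality holds because, given $\cC(0)$, the other edges are still open with probability $p$.

Exploring $\cC(0)$ edge by edge writes $h$ as a sum of martingale increments, so $\E[h^2]\lesssim\chi_{s+1}\lesssim s^\alpha$. Also $\E[\Psi^2]\le m\chi_s$. By the Cauchy--Schwarz inequality, $\Sigma\lesssim\sqrt m\,s^\alpha=\sqrt\zeta\,s^{2\alpha}$.
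\end{proof}

\subsection{Two adjacent arms}

Let $\mathbf e_1$ be the first basis vector and $e_0:=(0,\mathbf e_1)$. For integers $R\ge1$, set
\[
D(R):=R^{-2\alpha}\sum_{x,y\in\Lambda_R}\PP[\cT_{e_0}(x,y)].
\]
In this subsection we fix $c_0>0$, on which constants may depend, and take $R$ with $D(R)\ge c_0$. Let $\nu_R$ be the probability measure on triples $(\omega,x,y)$, with $x,y\in\Lambda_R$, proportional to $\one\{\omega\in\cT_{e_0}(x,y),\ e_0\text{ closed}\}\,\PP(\mathrm d\omega)$.

A triple has two arms, $(\cC(0),x)$ and $(\cC(\mathbf e_1)-\mathbf e_1,y-\mathbf e_1)$. Conditioning on either cluster and using $\chi_{R+1}\chi_{2R+2}\lesssim R^{2\alpha}$, we see that both have $(B,R+1)$-dominated laws, with $B=B(c_0)$. We write $M^i_s$ and $P^i_s$, $i=1,2$, for the quantities attached to them. Let $S_s$ be the number of edges $e\ne e_0$ with $e^-\in\cC(0)\cap\Lambda_s$ and $e^+\in\cC(\mathbf e_1)$.

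\begin{Lem}\label{lem:two}
For $2\le s\le R$, $\kappa,\zeta>0$ and every finite $I\subset\mathbb N$,
\begin{align}
\nu_R[P^1_s\ge\kappa s^\alpha,\ P^2_{3s}\le\zeta s^\alpha]&\lesssim\kappa^{-1}(\zeta+s^{-\alpha}),\label{eq:two1}\\
\nu_R[M^1_s\wedge M^2_s\ge\kappa s^{2\alpha},\ S_{2s}\le\zeta s^\alpha]&\lesssim\kappa^{-2}(\zeta+s^{-\alpha}),\label{eq:two2}\\
\sum_{k\in I}2^{-k\alpha}\nu_R[S_{2^k}]&\lesssim|I|^{1/2}.\label{eq:two3}
\end{align}
\end{Lem}

\begin{proof}
\textbf{Proof of \eqref{eq:two1}.} Call a bridge $e$ from $x$ to $y$ \emph{unbalanced} if at least $\kappa s^\alpha$ bridges meet $\Lambda_s(e^-)$, while at most $\zeta s^\alpha$ later bridges have their tail in $\Lambda_{3s}(e^+)$. On the event in \eqref{eq:two1}, opening $e_0$ makes it an unbalanced bridge.

A given bridge meets $\Lambda_s(e^-)$ for at most $\zeta s^\alpha+1$ unbalanced $e$, as one sees by applying the definition to the first such $e$. The proportion of unbalanced bridges is therefore at most $\kappa^{-1}(\zeta+s^{-\alpha})$. Translating $x$ to the origin, we bound the left side of \eqref{eq:two1} by a constant times
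\[
\kappa^{-1}(\zeta+s^{-\alpha})\,R^{-2\alpha}\sum_{a\in\Lambda_{2R}}\E[\#\{\text{bridges from $0$ to }a\}].
\]
The expectation is $O(g*g(a))$, so the sum is $O(R^{2\alpha})$.

\medskip
\textbf{Proof of \eqref{eq:two2}.} Translate the event by $u\in\Lambda_s$. The two marked points then lie in $\Lambda_{2R}$. Their clusters are distinct, and each has at least $\kappa s^{2\alpha}$ vertices in $\Lambda_{3s}$. At most $\zeta s^\alpha+1$ edges with tail in $\Lambda_s$ lead from the first cluster to the second, and $e_0+u$ is one of them. Summing over $u$, we bound $|\Lambda_s|$ times the left side of \eqref{eq:two2} by a constant times
\[
\frac{\zeta s^\alpha+1}{R^{2\alpha}\kappa^2s^{4\alpha}}\sum_{x,y\in\Lambda_{2R}}\ \sum_{a,b\in\Lambda_{3s}}\PP[\{x\lr a\}\circ\{b\lr y\}]\lesssim\frac{(\zeta s^\alpha+1)\,s^{2d}}{\kappa^2s^{4\alpha}}.
\]
Since $d=3\alpha$, this is \eqref{eq:two2}.

\medskip
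\textbf{Proof of \eqref{eq:two3}.} Let $\varphi:=\sum_{k\in I}2^{-k\alpha}\one_{\Lambda_{2^k}}$ and
\[
W_{x,y}:=\one\{e_0\text{ closed}\}\sum_e\varphi(e^-)\,\one\{e\text{ is a bridge from $0$ to $\mathbf e_1$ and from $x$ to }y\}.
\]
Opening an edge counted by $S_{2^k}$ produces such a bridge. Hence the left side of \eqref{eq:two3} is $O(R^{-2\alpha}\sum_{x,y\in\Lambda_R}\E[W_{x,y}])$. If $W_{x,y}>0$, then $\{0\lr x\}\circ\{\mathbf e_1\lr y\}$ occurs, so $\sum_{x,y}\PP[W_{x,y}>0]\lesssim R^{2\alpha}$. By the Cauchy--Schwarz inequality, it suffices to show that $\sum_{x,y}\E[W_{x,y}^2]\lesssim|I|R^{2\alpha}$.

Suppose that $(u,v)$ and a later edge $(u',v')$ both contribute to $W_{x,y}$. Then $\{0\lr x\lr u\}$, $\{v\lr u'\}$ and $\{v'\lr y\lr\mathbf e_1\}$ occur disjointly. If the edges coincide, the same holds without the middle event. The BK and tree-graph inequalities give
\[
\sum_{x,y\in\Lambda_R}\E[W_{x,y}^2]\lesssim R^{2\alpha}\sum_{u,u'}\varphi(u)\br u^{-\alpha}g(u-u')\br{u'}^{-\alpha}\varphi(u').
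\]
Expand both copies of $\varphi$, and consider the term with $u\in\Lambda_{2^k}$, $u'\in\Lambda_{2^l}$ and $k\le l$. Use $\br{u'}^{-\alpha}\le2^{l\alpha/2}\br{u'}^{-3\alpha/2}$ and \eqref{eq:conv}. The term is then at most a constant times
\[
2^{-(k+l)\alpha}\,2^{l\alpha/2}\sum_{u\in\Lambda_{2^k}}\br u^{-3\alpha/2}\lesssim2^{-(l-k)\alpha/2}.
\]
By symmetry, the sum over $k,l\in I$ is $O(|I|)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:thin}]
It is enough to find $B$, and $(B,\rho_j)$-dominated measures $Q_j$ with $\rho_j\to\infty$, such that
\begin{equation}\label{eq:goal}
\limsup_{j\to\infty}Q_j[M_s]=o(s^{2\alpha})\qquad\text{as }s\to\infty.
\end{equation}
Indeed, average $Q_j$ over the lattice symmetries, and pass to a subsequence along which $Q_j[a\in C]$ converges for each $a$, say to $f_0(a)$. By Lemma \ref{lem:mom} and \eqref{eq:goal}, $f:=2(f_0+g)$ satisfies \eqref{eq:f}. Since $Q_j[|z|\le2r]\le B\chi_{2r}/\chi_{2\rho_j}\to0$, the measure $Q_j[\,\cdot\mid|z|>2r]$ has the required properties for large $j$, with $2B$ in place of $B$.

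\medskip
\textbf{Case 1: $D(R)\to0$.} As $\chi_\rho\lesssim\rho^\alpha$, there are $\rho_j\to\infty$ with $\chi_{2\rho_j}\le2^{\alpha+1}\chi_{\rho_j}$. Take $Q_j(C,z)$ proportional to $\PP[\cC(0)=C]\one\{z\in\Lambda_{\rho_j}\}$. By the symmetries of the lattice, the double sum in \eqref{eq:M1} is $O(D(2Ks)(Ks)^{2\alpha})$. Letting $s\to\infty$ and then $K\to\infty$ gives \eqref{eq:goal}.

\medskip
\textbf{Case 2: $D(R_j)\ge c_0>0$ for some $R_j\to\infty$.} Let $Q_j$ be the law of the first arm under $\nu_{R_j}$. We may assume that $2^{-k\alpha}\nu_{R_j}[S_{2^k}]$ converges for each $k$. By \eqref{eq:two3}, the limits tend to $0$ as $k\to\infty$. Markov's inequality and \eqref{eq:two2} then give, for every $\kappa>0$,
\begin{equation}\label{eq:notboth}
\lim_{s\to\infty}\limsup_{j\to\infty}\nu_{R_j}[M^1_s\wedge M^2_s\ge\kappa s^{2\alpha}]=0.
\end{equation}
Fix $\kappa,\beta>0$. Using \eqref{eq:M2}, then \eqref{eq:two1}, then Lemma \ref{lem:PtoM}, choose $K$ and $\kappa_1,\kappa_2,\kappa_3>0$ such that each of the events
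\begin{gather*}
\{M^1_s\ge\kappa s^{2\alpha},\ P^1_{Ks}\le\kappa_1s^\alpha\},\qquad\{P^1_{Ks}\ge\kappa_1s^\alpha,\ P^2_{3Ks}\le\kappa_2s^\alpha\},\\
\{P^2_{3Ks}\ge\kappa_2s^\alpha,\ M^2_{3Ks}\le\kappa_3s^{2\alpha}\}
\end{gather*}
has probability at most $\beta$ when $s$ is large and $R_j\ge3Ks$. Outside these events, $M^1_s\ge\kappa s^{2\alpha}$ implies $M^1_{3Ks}\wedge M^2_{3Ks}\ge(\kappa\wedge\kappa_3)s^{2\alpha}$. Since $\beta$ is arbitrary, \eqref{eq:notboth} shows that $\limsup_jQ_j[M_s\ge\kappa s^{2\alpha}]\to0$ as $s\to\infty$. The second moment bound of Lemma \ref{lem:mom} turns this into \eqref{eq:goal}.
\end{proof}

\section{Reversing the Simon--Lieb inequality at a stopping time}\label{sec:glue}

We will only follow the first coordinate of a path. A \emph{walk} is an unbounded sequence of integers $X=(X_i)_{i\ge0}$ with $X_0=0$ and $|X_{i+1}-X_i|\le1$. For a path $\pi$ from $0$, let $X(\pi)$ be the sequence of its first coordinates, continued by unit steps away from $0$ (upwards, if the sequence ends at $0$).

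\begin{Def}
Fix an integer $r$ and $\varepsilon>0$.

A \emph{stopping rule} consists of a random index $\iota$, taking finitely many values, and a stopping time $\sigma_\iota$ for each value. We require that, for every walk $X$, the time $\sigma_\iota(X)$ is finite and $|X_i|\le r/2$ for $i\le\sigma_\iota(X)$. We write $\mathbf E_\iota$ for the average over $\iota$.

A walk $X'$ is a \emph{graft} of a walk $b$ onto $X$ at time $\sigma$ if $X'=X$ on $[0,\sigma]$ and there are times $a\ge\sigma$ and $a'\ge0$ such that
\[
\max_{\sigma\le i\le a}|X'_i-X_\sigma|\le r^\varepsilon,\qquad\max_{i\le a'}|b_i|\le r^\varepsilon,\qquad X'_{a+i}-X'_a=b_{a'+i}-b_{a'}\ \text{ for all }i\ge0.
\]
\end{Def}

The next result says that a statistic which is small along \emph{every} walk remains small when the future is replaced by an independent sample from a fixed symmetric law.

\begin{Prop}\label{prop:glue}
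Let $\varepsilon\in(0,1)$. For every large enough $r$, there is a probability measure $\mathbf Q$ on walks, invariant under $b\mapsto-b$, with the following property. Consider a stopping rule and functions $Y(\iota,X)$ and $Z(\iota,X,b)$ such that:
\begin{enumerate}
\item[(i)] $\mathbf E_\iota[e^{Y(\iota,X)}]\le1$ for every walk $X$;
\item[(ii)] $|Z|\le\varepsilon^{-1}\log r$, and $Z(\iota,X,b)$ depends on $X$ only up to time $\sigma_\iota(X)$;
\item[(iii)] $Z(\iota,X,b)\le Y(\iota,X')$ for every graft $X'$ of $b$ onto $X$ at time $\sigma_\iota(X)$.
\end{enumerate}
Then there is a walk $X$, which reaches $\{-r,r\}$ in fewer than $r^{\alpha+\varepsilon}$ steps, such that
\[
\mathbf E_\iota\big[\mathbf Q[Z(\iota,X,\cdot)]\big]\le\varepsilon\log r.
\]
\end{Prop}

\subsection{Open paths are tame}

Let $f$ be given by Proposition \ref{prop:thin}. The function $\bar f(a):=\sum_{b\in\Lambda_1(a)}f(b)$ also satisfies \eqref{eq:f}. Fix $\theta\in(0,1/100)$, and set $t:=r^\theta$ and $\ell:=(\log r)^4$.

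\begin{Def}
A path $\pi\subset\Lambda_r$ starting at $0$ is \emph{tame} if:
\begin{enumerate}
\item[(T1)] $|\pi\cap\Lambda_s(y)|\le s^\alpha(\log r)^2$ for all $y\in\Lambda_r$ and all integers $1\le s\le2r$;
\item[(T2)] $\sum_{a\in\pi[0,u]}\bar f(a-u)\le\theta\log r$ for all $u\in\pi$;
\item[(T3)] whenever $x\in\pi$ and $\pi$ leaves $\Lambda_t(x)$ after visiting $x$, there is a later vertex $u$ with $\pi[x,u]\subset\Lambda_t(x)$ and $\mathrm{dist}(u,\pi[0,x])\ge\ell$.
\end{enumerate}
\end{Def}

\begin{Lem}\label{lem:tame}
For large $r$, with probability at least $1-r^{-d-1}$, every open path in $\Lambda_r$ starting at $0$ is tame.
\end{Lem}

\begin{proof}
For a finitely supported $F:\Z^d\to[0,1]$, define $A_Fh(x):=\sum_y\tau(x,y)F(y)h(y)$. We have $e^{F/2}\le1+F$. Expanding $\prod_{a\in\pi}(1+F(a))$ and using the BK inequality gives
\begin{equation}\label{eq:chain}
\E\Big[\max_\pi\exp\Big(\frac12\sum_{a\in\pi}F(a)\Big)\Big]\le\sum_{k\ge0}A_F^k1(0),
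\end{equation}
where the maximum is over open paths from $0$.

For (T1), take $F=cs^{-\alpha}\one_{\Lambda_s(y)}$, with $c>0$ so small that $A_F1\le1/2$. By \eqref{eq:chain}, the bound for given $(y,s)$ fails with probability at most $2e^{-c(\log r)^2/2}$. A union bound suffices.

For (T2), let $o_s:=s^{-2\alpha}\sum_{a\in\Lambda_{2s}}\bar f(a)$, which tends to $0$. Splitting according to whether $|x-y|\le\kappa s$, we get for all $x$ and $\kappa\in(0,1)$
\[
\sum_{s<|y|\le2s}g(x-y)\bar f(y)\lesssim(\kappa+1/s)^\alpha+\kappa^{-2\alpha}o_s.
\]
If $|x|\ge4s$, the sum is also $O(o_s(s/|x|)^{2\alpha})$. So it is at most $o'_s(1\wedge s/\br x)^{2\alpha}$ for some $o'_s\to0$. Put $w(x):=\br x^{-\alpha/2}$. Multiplying by $s^{-\alpha/2}$ and summing over dyadic $s\ge s_0$ gives
\[
\sum_{|y|>s_0}g(x-y)\bar f(y)w(y)\lesssim w(x)\sup_{s\ge s_0}o'_s.
\]
Let $\lambda:=12d/\theta$. We can thus fix $s_0$, independently of $r$, so that $F:=\lambda\bar f\one_{\Lambda_{2r}\setminus\Lambda_{s_0}}$ satisfies $F\le1$ and $A_Fw\le w/2$. Since $1\le(2r)^{\alpha/2}w$ on $\Lambda_{2r}$, the right side of \eqref{eq:chain} is $O(r^{\alpha/2})$.

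If (T2) fails at $u$ and $r$ is large, then the path $\pi[0,u]-u$, read backwards, has $\sum F\ge\frac12\lambda\theta\log r$. Summing over $u$, (T2) fails with probability $O(r^{d+\alpha/2-3d})$.

Finally, suppose that (T3) fails at $x$, and fix an integer $k$. For $1\le i\le k$, let $x_i$ be the first vertex after $x$ at distance $i\lfloor t/k\rfloor$ from $x$. There are $a_i\in\pi[0,x]$ with $|a_i-x_i|<\ell$, and these are at mutual distance at least $t/2k$. The path contains disjoint connections from $x$ through $x_1,\dots,x_k$, and through the $a_i$ in some order. By the BK inequality, the probability of this is at most
\[
C_k\,r^d\,t^{\alpha k}\,\ell^{dk}\,t^{-2\alpha(k-1)}=C_k\,r^d\,\ell^{dk}\,t^{-\alpha(k-2)}.
\]
This is $o(r^{-d-1})$ if $k$ is large enough in terms of $\theta$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:glue}}

Let $\theta<\varepsilon/100$, to be chosen at the end, and let $Q$ be given by Proposition \ref{prop:thin}. For an arm $(C,z)$, let $\Gamma$ be its canonical path from $0$ to $z$. Put $Q':=Q[\,\cdot\mid|z_1|=|z|]$, so that $Q'\le dQ$. We define $\mathbf Q$ as the law of $X(\Gamma)$ under $Q'$. It is symmetric because $Q'$ is invariant under $x\mapsto-x$.

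For each $\iota$, let $\mathcal G_\iota$ be the set of paths $\pi\subset\Lambda_r$ from $0$ which satisfy (T1), (T2) and the following condition. The time $\sigma_\iota(X(\pi))$ corresponds to a vertex $x$ of $\pi$, the endpoint $u$ of $\pi$ is the first vertex after $x$ at distance at least $\ell$ from $\pi[0,x]$, and $\pi[x,u]\subset\Lambda_t(x)$. Below, $x$ and $u$ always refer to these vertices. Set
\[
\bar Z(\iota,X):=\mathbf Q[Z(\iota,X,\cdot)],\qquad\Xi:=\mathbf E_\iota\sum_{\pi\in\mathcal G_\iota}\PP[\Gamma_u=\pi]\,e^{\bar Z(\iota,X(\pi))}.
\]
We bound $\Xi$ from below by cutting paths, and from above by gluing them.

\medskip
\textbf{Step 1: the lower bound.} Sample an arm from $Q$, and stop $\Gamma$ at its first vertex $y$ with $|y|=r$. Let $\mathcal A$ be the event that the stopped path is tame and $|y_1|=r$. By Lemma \ref{lem:tame}, the BK inequality and \eqref{eq:leg}, tameness fails with probability $O(r^d\cdot r^{-d-1})$. By symmetry, $Q[\mathcal A]\ge1/2d$ for large $r$.

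On $\mathcal A$, the walk $X(\Gamma)$ reaches $\pm r$ in fewer than $r^{\alpha+\varepsilon}$ steps, by (T1). By (T3), the path $\Gamma$ begins with an element of $\mathcal G_\iota$ for every $\iota$. Lemma \ref{lem:prefix} and \eqref{eq:leg} give $Q[\Gamma\text{ begins with }\pi]\lesssim\PP[\Gamma_u=\pi]$. By (ii) and Jensen's inequality,
\begin{equation}\label{eq:low}
\Xi\gtrsim Q\big[\one_{\mathcal A}\exp\big(\mathbf E_\iota[\bar Z(\iota,X(\Gamma))]\big)\big].
\end{equation}

\medskip
\textbf{Step 2: most arms can be glued.} Fix $\iota$ and $\pi\in\mathcal G_\iota$. Call an arm $(C,z)$ \emph{compatible} if:
\begin{enumerate}
\item[(a)] $\Gamma+u$ avoids $\pi[0,x]$;
\item[(b)] some edge $e_*\subset\Lambda_{t^7}$ lies on every path in $C$ from $\Lambda_{3t}$ to $z$;
\item[(c)] no path in $C$ from $\Lambda_{t^7}$ to $z$ leaves $\Lambda_{t^{49}}$ and later returns to $\Lambda_{t^7}$.
\end{enumerate}
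We bound the $Q'$-probabilities of failure with the BK inequality and \eqref{eq:leg}. For (a), a dyadic decomposition and (T1) give the bound $\sum_{a\in\pi[0,x]}g(a-u)\lesssim(\log r)^2\ell^{-\alpha}$.

If (b) fails, contract $\Lambda_{3t}$ to a point. Let $y$ be the tail of the first bridge from this point to $z$, or $y=z$ if there is none. Then $|y|>t^7-1$. By Menger's theorem, there are two paths from $\Lambda_{3t}$ to $y$ and one from $y$ to $z$, all edge-disjoint. By \eqref{eq:conv}, this has probability $O(t^{2d}t^{-7\alpha})=O(t^{-\alpha})$.

Similarly, (c) fails with probability $O(t^{14d}t^{-49\alpha})=O(t^{-7\alpha})$. So the arm is compatible with probability $1-o(1)$, uniformly in $\pi$.

Let $N$ be the number of vertices of $\pi$ within distance $1$ of $C+u$. By (T2), $Q'[N]\le d\theta\log r$. Apply Jensen's inequality to $Q'$ conditioned on compatibility. By (ii), the conditioning changes the mean of $Z$ by $o(\log r)$. Hence there is $C_1=C_1(d)$ such that, for large $r$,
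\begin{equation}\label{eq:jensen}
e^{\bar Z(\iota,X(\pi))}\le r^{C_1\theta}\,Q'\big[\one\{\text{compatible}\}\,(1-p)^{2dN}\,e^{Z(\iota,X(\pi),X(\Gamma))}\big].
\end{equation}

\medskip
\textbf{Step 3: the glued path.} Let $(C,z)$ be compatible and $z':=z+u$. Note that $z'\in\Lambda_{2\rho}\setminus\Lambda_r$. Delete the vertices of $\pi$ from $C+u$, and let $\widetilde C$ be the component of $z'$ in what remains. Let $e$ be the edge by which $\Gamma+u$ leaves $\pi$ for the last time. By (a), $e^-\in\pi[x,u]$ and $e^+\in\widetilde C\cap\Lambda_{3t}(u)$.

Let $\pi'$ consist of $\pi[0,e^-]$, the edge $e$, and the canonical path from $e^+$ to $z'$ in $\widetilde C$. It depends only on $(\pi,\widetilde C,z',e)$. We claim that $X(\pi')$ is a graft of $X(\Gamma)$ onto $X(\pi)$ at time $\sigma_\iota$.

By (b), both $\Gamma+u$ and $\pi'[e^+,z']$ cross $e_*+u$. By (c), they stay in $\Lambda_{t^{49}}(u)$ until they do. After that, $\Gamma+u$ is the canonical path to $z'$ in the component of $z'$ in $(C\setminus e_*)+u$. This component misses $\Lambda_{3t}(u)\supset\pi[x,u]$. Together with (a), this shows that the last part of $\Gamma+u$ lies in $\widetilde C$. It is then also canonical in $\widetilde C$, so the two paths agree after $e_*+u$. Finally, $2t^{49}\le r^\varepsilon$, and $z_1$ and $z_1'$ have the same sign. This proves the claim, and (iii) gives
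\begin{equation}\label{eq:ZY}
Z(\iota,X(\pi),X(\Gamma))\le Y(\iota,X(\pi')).
\end{equation}

\medskip
\textbf{Step 4: the upper bound.} Fix $(\pi,\widetilde C,z',e)$, and consider the compatible arms which produce it. The events $\{\cC(u)=C+u\}$ are disjoint. Each implies that $\widetilde C$ is the cluster of $z'$ in the lattice with the vertices of $\pi$ deleted. At most $2dN$ edges join $\widetilde C$ to $\pi$, so
\begin{equation}\label{eq:close}
\sum_C\PP[\cC(0)=C]\,(1-p)^{2dN}\le\PP[\cC(z')=\widetilde C].
\end{equation}
Next, let $E$ be the event that $\pi$ is the first open path from $0$ to $u$ among those avoiding $\widetilde C$. This event contains $\{\Gamma_u=\pi\}$ and is independent of $\{\cC(z')=\widetilde C\}$. On $\{\cC(z')=\widetilde C\}$, it coincides with $\{\Gamma_u=\pi\}$. Therefore
\begin{equation}\label{eq:join}
\PP[\Gamma_u=\pi]\,\PP[\cC(z')=\widetilde C]\le\PP[\Gamma_u=\pi,\ \cC(z')=\widetilde C].
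\end{equation}

On the last event, $e$ is closed. Opening it multiplies the probability by $p/(1-p)$, makes $e$ a bridge from $0$ to $z'$, and gives $\Gamma_{z'}=\pi'$. The new configuration, together with $\iota$ and $z'$, determines $x$, because $\sigma_\iota$ is a stopping time. There are then $O(t^{2d})$ choices for $(u,e)$, and each determines $\pi$ and $\widetilde C$. Combining \eqref{eq:jensen}--\eqref{eq:join} with the domination of $Q'$, and then using (i), we obtain
\[
\Xi\lesssim r^{C_1\theta}\,t^{2d}\,\chi_{2\rho}^{-1}\sum_{z'\in\Lambda_{2\rho}}\E\Big[\one\{0\lr z'\}\,\mathbf E_\iota\big[e^{Y(\iota,X(\Gamma_{z'}))}\big]\Big]\le r^{(C_1+2d)\theta}.
\]
Choose $\theta$ with $(C_1+2d)\theta<\varepsilon$. Comparing with \eqref{eq:low}, for large $r$ some arm in $\mathcal A$ satisfies $\mathbf E_\iota[\bar Z(\iota,X(\Gamma))]\le\varepsilon\log r$. None of the conditions on $r$ depends on the stopping rule, on $Y$ or on $Z$. \qed

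\section{Oscillations and the proof of Theorem \ref{thm:main}}\label{sec:osc}

Let $r=2^n$, let $\varepsilon<1/4$, and let $\mathbf Q$ be given by Proposition \ref{prop:glue}. We use the set of scales $\cS:=\Z\cap[2\varepsilon n,(1-\varepsilon)n]$. Uniformly in $k\in\cS$, we have $r^\varepsilon=o(2^k)$ and $2^k=o(r)$.

A walk $b$ \emph{$(s,L,M)$-oscillates} if, before $|b|$ reaches $Ls$, there are $M$ time intervals with disjoint interiors over each of which the increment of $b$ has absolute value at least $s$. Set
\[
q_k(L,M):=\mathbf Q[b\ (2^k,L,M)\text{-oscillates}],\qquad q(L,M):=\frac1{|\cS|}\sum_{k\in\cS}q_k(L,M).
\]
In the next two lemmas the parameters are fixed first. The conclusions hold if $\varepsilon$ is then small enough, and $n$ is then large enough.

\begin{Lem}\label{lem:upper}
For integers $L\ge3$, $M\ge2$ and $K\ge1$,
\[
q(L,M)\le\alpha\,\frac{\log(32KL)}{\log M}+\frac4K.
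\]
\end{Lem}

\begin{Lem}\label{lem:lower}
For integers $L\ge8$ and $M\ge1$, and for $\xi>0$,
\[
q(L,M)\ge1-\frac{16(M+1)}{L^2}-\xi.
\]
\end{Lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the theorem fails, then \eqref{eq:H} holds. Take $L=2^{6j}$, $M=2^{11j}$, $K=100$ and $\xi=1/100$. As $j\to\infty$, the bound in Lemma \ref{lem:upper} tends to $\frac{6\alpha}{11}+0.04\le\frac{10}{11}+0.04<0.95$. The bound in Lemma \ref{lem:lower} tends to $0.99$. For large $j$, this is a contradiction.
\end{proof}

Both lemmas use stopping rules of the same form. Given a walk $X$, a time $t_0$ and an integer $h\ge1$, let $t_{i+1}$ be the first time after $t_i$ at which $|X-X_{t_i}|=h$. We call these the \emph{$h$-step times}, and we put $\Delta_i:=(X_{t_{i+1}}-X_{t_i})/h\in\{-1,1\}$.

We fix an integer $G$ and a residue class $\cS'\subset\cS$ modulo $G$, and go through the levels $k\in\cS'$ in decreasing order. Each level starts when the previous one ends, the first at time $0$. Level $k$ has its own step size, and ends at one of its step times, $\sigma^k$, chosen with fresh randomness. The stopping time $\sigma$ is the end of the last level. Level $k$ will move the walk by $O(2^k)$, so that $|X|\le r/2$ up to time $\sigma$.

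\begin{proof}[Proof of Lemma \ref{lem:upper}]
Choose $G$ with $16KL\le2^G\le32KL$. At level $k$, use steps of size $h=2^{k-2}$. Let $T(J)$ be the first $i$ with $|\Delta_0+\dots+\Delta_{i-1}|=5LJ$. Pick $i_k\in\{1,\dots,M\}$ and $J_k\in\{1,\dots,K\}$ uniformly and independently, and end the level after $i_k\wedge T(J_k)$ steps. Level $k$ moves the walk by at most $5KLh$. By the choice of $G$, all later levels together move it by less than $h$. Let $I:=\{k\in\cS':i_k\le T(J_k)\}$.

\medskip
\textbf{The set $I$ is small along a short walk.} Fix $X$. The time $\sigma$ determines all the $\sigma^k$, one after the other: $\sigma^k$ is the last step time of level $k$ not exceeding $\sigma$. Given the earlier levels, the probability that level $k$ ends at a specified time is at most $1/M$ with $k\in I$, and at most $1/K$ with $k\notin I$. So $\mathbf E_\iota[M^{|I|}\one\{\sigma=i\}]\le(1+1/K)^{|\cS'|}$ for each $i$. If $X$ reaches $\pm r$ in fewer than $r^{\alpha+\varepsilon}$ steps, summing over $i$ and using Jensen's inequality gives
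\begin{equation}\label{eq:I}
\mathbf E_\iota[|I|]\,\log M\le(\alpha+\varepsilon)\log r+|\cS'|/K.
\end{equation}

\medskip
\textbf{Oscillations are rare outside $I$.} Let $E_k:=\{T(J_k)<M\le T(J_k+1)\}$. Given $X$ and the earlier levels, $E_k$ holds for at most one value of $J_k$. Hence (i) and (ii) of Proposition \ref{prop:glue} hold for
\[
Y:=\sum_{k\in\cS'}\Big(\one_{E_k}-\frac2K\Big),\qquad Z:=\sum_{k\in\cS'}\Big(\one\{k\notin I,\ b\ (2^k,L,M)\text{-oscillates}\}-\frac2K\Big).
\]

To check (iii), let $X'$ be a graft, let $k\notin I$, and suppose that $b$ oscillates at this scale. Then $T(J_k)<M$, and $\sigma^k$ is the step time of index $T(J_k)$. All but possibly the first of the $M$ intervals start after the time $a'$ in the definition of a graft. They give $M-1$ intervals after $\sigma^k$ over which $X'$ moves by at least $4h$. Each of these has a step time in its interior. From $\sigma^k$ until they end, $|X'-X'_{\sigma^k}|\le h+2r^\varepsilon+4Lh<5Lh$. So $T(J_k+1)>T(J_k)+M-1$, and $E_k$ holds for $X'$.

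Proposition \ref{prop:glue} now gives a walk which satisfies \eqref{eq:I} and
\[
\sum_{k\in\cS'}q_k(L,M)\le\mathbf E_\iota[|I|]+\frac{2|\cS'|}K+\varepsilon\log r.
\]
Sum over the $G$ residue classes and divide by $|\cS|\ge(1-3\varepsilon)n-1$. Since $2+1/\log2<4$, the lemma follows for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lower}]
\textbf{Choice of the step sizes.} We first find scales at which the side through which $b$ exits is stable under small shifts. Let $\beta>0$. By Lemma \ref{lem:upper}, we can fix $M_0$ with $q(3,M_0)\le\beta$. Let $N_0:=\lceil M_0/\beta\rceil$ and $\vartheta:=1/(10N_0)$.

Let $\mathrm{sg}_s(b)$ be the sign of $b$ at the first time that $|b|\ge(1+\vartheta)s$. Say that $b$ is \emph{undecided} at $s$ if, by that time, it has taken both a value at least $(1-\vartheta)s$ and a value at most $-(1-\vartheta)s$. If $b$ is not undecided and $|c|\le\vartheta s$, then $b+c$ exits $(-s,s)$ on the side $\mathrm{sg}_s(b)$.

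Consider the candidates $s=\lfloor2^k(1+i/N_0)\rfloor$, $0\le i<N_0$. The intervals $[(1-\vartheta)s,(1+\vartheta)s]$ are disjoint and lie in $[2^{k-1},\frac52\cdot2^k]$. If $b$ is undecided at $s$, it has an increment of size at least $2^k$ while the running maximum of $|b|$ crosses the corresponding interval. So a walk which does not $(2^k,3,M_0)$-oscillate is undecided at fewer than $M_0$ candidates. We can therefore choose $s_k\in[2^k,2^{k+1}]$ such that
\begin{equation}\label{eq:und}
\frac1{|\cS|}\sum_{k\in\cS}\mathbf Q[b\text{ is undecided at }s_k]\le q(3,M_0)+\frac{M_0}{N_0}\le2\beta.
\end{equation}

\medskip
\textbf{Comparison with simple random walk.} Let $j:=M+1$. Let $\psi:\{-1,1\}^j\to\{0,1\}$ be the indicator that all partial sums have absolute value less than $L/4$. Its uniform average $\bar\psi$ is at least $1-16j/L^2$, by Kolmogorov's inequality. Revealing the signs one at a time, we can write
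\[
\psi(y_0,\dots,y_{j-1})=\bar\psi+\sum_{l=0}^{j-1}F_l(y_0,\dots,y_{l-1})\,y_l,\qquad|F_l|\le1.
\]

Fix a large integer $m$, and then $G$ with $2^G\ge8(j+m)/\vartheta$. At level $k$, use steps of size $s_k$, and stop after $i$ steps, where $i$ is uniform in $\{j,\dots,j+m-1\}$. The later levels move the walk by at most $\vartheta s_k/2$. Define
\[
H_k:=\sum_{l=0}^{j-1}F_l(\Delta_{i-l},\dots,\Delta_{i-1}),\qquad U_k:=\bar\psi-\psi(\Delta_i,\dots,\Delta_{i+j-1})+H_k\Delta_i.
\]
Note that $H_k$ depends on $X$ only up to time $\sigma^k$.

With $w_{l,i}:=F_l(\Delta_{i-l},\dots,\Delta_{i-1})\Delta_i$, we have $U_k=\sum_l(w_{l,i}-w_{l,i+l})$. So $|U_k|\le2j$. For every walk, and given the earlier levels, the average of $U_k$ over $i$ telescopes and is at most $j^2/m$. By Hoeffding's lemma, the average of $e^{U_k/m}$ is at most $e^{3j^2/m^2}$. Hence (i) holds for
\[
Y:=\frac1m\sum_{k\in\cS'}\Big(U_k-\frac{3j^2}m\Big).
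\]

Now let $X'$ be a graft of $b$. Between times $\sigma^k$ and $a$, we have $|X'-X'_{\sigma^k}|<s_k$. From time $a$ on, $X'-X'_{\sigma^k}$ follows $b+c$, where $|c|\le\vartheta s_k/2+2r^\varepsilon\le\vartheta s_k$. This has two consequences.
\begin{itemize}
\item We have $\Delta_i=\mathrm{sg}_{s_k}(b)$, unless $b$ is undecided at $s_k$.
\item If $\psi(\Delta_i,\dots,\Delta_{i+j-1})=1$, then $b$ $(2^k,L,M)$-oscillates. Indeed, the last $M$ of these $j$ steps are increments of $b$, and until they end $|b|<(L/4+2)s_k\le L2^k$.
\end{itemize}
Thus (iii), and also (ii) for small $\varepsilon$, hold for
\begin{multline*}
Z:=\frac1m\sum_{k\in\cS'}\Big(\bar\psi-\one\{b\ (2^k,L,M)\text{-oscillates}\}+H_k\,\mathrm{sg}_{s_k}(b)\\
-2j\,\one\{b\text{ is undecided at }s_k\}-\frac{3j^2}m\Big).
\end{multline*}

Since $\mathbf Q$ is symmetric, $\mathbf Q[\mathrm{sg}_{s_k}]=0$. Apply Proposition \ref{prop:glue}, sum over the residue classes and use \eqref{eq:und}. This gives
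\[
q(L,M)\ge\bar\psi-4j\beta-\frac{3j^2}m-\frac{mG\,\varepsilon\log r}{|\cS|}.
\]
It remains to take $\beta$ small, then $m$ large, and then $\varepsilon$ small.
\end{proof}

\section{Derivation of the exponent bounds}\label{sec:exp}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Let $a:=d-2+\eta\ge0$. Theorem \ref{thm:main} gives $a<2d/3$. This is the stated bound on $\eta$, and it is equivalent to $1/\delta_0=a/(2d-a)<1/2$.

Gladkov \cite[Theorem 1.1]{Gla} proved that $\PP[x\lr y\lr z]^2\le8\,\tau(x,y)\tau(y,z)\tau(x,z)$. For $M:=|\cC(0)\cap\Lambda_s|$, this inequality and \eqref{eq:star} give
\[
\E[M]\gtrsim s^{d-a},\qquad\E[M^2]\lesssim\sum_{x,y\in\Lambda_s}\big(\br x\br y\br{x-y}\big)^{-a/2}\lesssim s^{2d-3a/2}.
\]
Use $M\wedge n\ge M-M^2/n$, with $s^{d-a/2}$ a small multiple of $n$. We obtain
\[
\E[|\cC(0)|\wedge n]\gtrsim n^{(d-a)/(d-a/2)}=n^{1-1/\delta_0}.
\]

For an integer $n$, the variable $\Psi:=|\cC(0)|\wedge n$ is determined by an exploration which reveals at most $2d\Psi$ edges. Let $h$ be the sum of $\omega_e-p$ over these edges. As in Lemma \ref{lem:PtoM},
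\[
p(1-p)\frac{\mathrm d}{\mathrm dp}\E_p[\Psi]=\E_p[\Psi h]\le\big(n\,\E_p[\Psi]\big)^{1/2}\big(2d\,\E_p[\Psi]\big)^{1/2}.
\]
Hence $\frac{\mathrm d}{\mathrm dp}\log\E_p[\Psi]\lesssim\sqrt n$ on $[p_c/2,p_c]$. Taking $n=\lfloor(p_c-p)^{-2}\rfloor$ and integrating from $p$ to $p_c$ gives
\[
\chi(p)\ge\E_p[\Psi]\gtrsim\E_{p_c}[\Psi]\gtrsim(p_c-p)^{-\gamma_0}.\qedhere
\]
\end{proof}

\end{document}
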